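\documentclass[11pt,a4paper]{article}
\usepackage{amsfonts,amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\heading}[1]{\smallskip\par\noindent{\bf #1}}
\newcommand{\reduction}[3]{\begin{center}\fbox{\begin{tabular}{rp{12cm}}
{\bf Reduction:}&#1\\{\bf Input:}&#2\\{\bf Output:}&#3\end{tabular}}\end{center}}
\def\calO{{\mathcal O}}
\def\Aut{{\rm Aut}}
\def\eg{{\rm eg}}
\def\eps{\varepsilon}
\def\Flatten{{\bf Flatten}}
\def\Map{{\bf Map}}
\def\Strands{{\bf Strands}}
\def\Ring{{\bf Ring}}

\title{Isomorphism of graphs on surfaces:\\ a linear kernel in linear time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The Euler genus of a graph is the least $g$ such that the graph embeds in a closed surface of Euler characteristic $2-g$.
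We show that canonical labeling of a graph of Euler genus $g$ reduces, in linear time, to canonical labeling of graphs of total size $\calO(g)$.
Consequently, isomorphism of graphs with $n$ vertices and $m$ edges can be tested in time $\calO(n+m)+2^{(\log g)^{\calO(1)}}$, where the linear term does not depend on $g$.
Generators of the automorphism group are obtained, in compressed form, within the same time.
The previous bounds for isomorphism were $f(g)n$ with $f$ unspecified, $2^{\calO(g^4\log g)}n^{\calO(1)}$, and $n^{(\log g)^{\calO(1)}}$.
The algorithm is deterministic and needs neither an embedding nor the value of $g$.
\end{abstract}

\section{Introduction}

The \emph{Euler genus} $\eg(G)$ of a graph $G$ is the least $g$ such that $G$ embeds in a closed surface, orientable or not, of Euler characteristic $2-g$.
A \emph{canonical labeling} orders the vertices of every graph so that isomorphic graphs become identical.
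In this paper, we determine how the cost of canonical labeling, and hence of isomorphism testing, depends on the genus.

Kawarabayashi, Mohar, Nedela and Zeman~\cite{KMNZ} compute the automorphism group of a map on a fixed surface in linear time, and they ask whether this can also be done for graphs of bounded genus.
A graph comes without an embedding, and its automorphisms need not preserve any.
For instance, replacing each vertex of a cycle of length $k$ by two twins gives a $4$-connected toroidal graph with at least $2^k$ automorphisms, while a map has only linearly many.

Put $\|G\|:=|V(G)|+|E(G)|$.
Let $\tau(k)$ be a superadditive bound on the time needed to compute a canonical labeling and generators of the automorphism group of an \emph{arbitrary} graph of size at most $k$.
By Babai's theorems~\cite{Bab16,Bab19} and Mathon's reduction~\cite{Mat}, one can take $\tau(k)=2^{(\log k)^{\calO(1)}}$.
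We prove the following.

\begin{theorem}\label{thm:main}
There are an absolute constant $C$ and a deterministic algorithm which, given a graph $G$, computes a canonical labeling of $G$ and stores a generating set of $\Aut(G)$ in time
$$\calO\big(\|G\|+\tau(Cg)\big),\qquad\text{where } g=\eg(G).$$
In particular, the time is $\calO(\|G\|)+2^{(\log (g+2))^{\calO(1)}}$.
\end{theorem}

Here a set of automorphisms is \emph{stored} if we have a data structure from which any one of them can be written out in time $\calO(\|G\|)$.
Some such convention is needed, since already for a tree the group may require linearly many generators.
With this convention, Theorem~\ref{thm:main} answers the question of~\cite{KMNZ}.
It follows from a kernelization theorem.

\begin{theorem}\label{thm:kernel}
A $3$-connected colored graph $G$ can be transformed in time $\calO(\|G\|)$ into a colored graph $G'$ of size $\calO(\eg(G)+1)$, so that isomorphic inputs give isomorphic outputs.
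A canonical labeling of $G$ and a stored generating set of $\Aut(G)$ are recovered from those of $G'$ in time $\calO(\|G\|)$.
\end{theorem}

\heading{Isomorphism of graphs of bounded genus.}
Hopcroft and Wong~\cite{HW} test isomorphism of planar graphs in linear time.
Polynomial time for each fixed genus goes back to Filotti and Mayer~\cite{FM} and Miller~\cite{Mil80}.
Three incomparable bounds came later.
Kawarabayashi~\cite{Kaw} announced time $f(g)n$, with no explicit bound on $f$.
Neuen obtained $n^{(\log g)^{\calO(1)}}$ in~\cite{Neu1} and $2^{\calO(g^4\log g)}n^{\calO(1)}$ in~\cite{Neu2}.
Neuen's algorithms apply more generally to graphs with no $K_{3,h}$ minor, and a bound $f(h)n^{\calO(1)}$ is known for graphs with no $K_h$ minor~\cite{LPPS}.
For the genus, Theorem~\ref{thm:main} improves all of these bounds at once.
The time stays linear up to $g=2^{(\log n)^{c}}$, for some $c>0$.

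\heading{General graph isomorphism.}
Every graph of size $k$ has Euler genus at most $k$.
So an algorithm with running time $f(g)n^{\calO(1)}$ handles all graphs in time $f(k)k^{\calO(1)}$.
Theorem~\ref{thm:main} is the converse: up to a linear additive term, genus $g$ is no harder than size $\calO(g)$.
Progress on the general problem therefore transfers to the genus.
For example, the $n^{\calO(\log n)}$ test announced in~\cite{HJ} gives an isomorphism test for $3$-connected graphs in time $\calO(\|G\|)+g^{\calO(\log g)}$.

\heading{Our approach.}
As in~\cite{HW,KMNZ}, we shrink the input by invariant reductions and record the removed structure in colors.
Those reductions need an embedding, and we have none.
We show that most of the graph is either narrow, or close to a small set of vertices, or has faces that are \emph{forced}: a neighborhood of constant size determines them in every embedding of minimum genus.
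The main point is that this constant does not depend on $g$.
Forced regions can then be rebuilt freely, and the genus does not grow.

Several ingredients come from earlier work.
The idea that a disagreement between two embeddings must spread exponentially is due to Seymour and Thomas~\cite{ST} and Mohar~\cite{Moh}; Houdaigoui and Kawarabayashi~\cite{HK} use it to bound excluded minors.
The replacement of pieces with small boundary adapts protrusion replacement~\cite{BFL}, and the recursion in Lemma~\ref{lem:recursion} is modeled on bidimensionality arguments~\cite{FLRS}.
To choose pieces invariantly, we pass to a local limit in the sense of Benjamini and Schramm~\cite{BS} and use the structure of its ends~\cite{CLM,DK}.

\heading{Constants.}
We work on a word RAM.
The algorithm uses finitely many absolute constants and finite tables.
We prove that they exist, by compactness and well-quasi-ordering, but we do not compute them.
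One algorithm serves all values of $g$.

\heading{Structure of the paper.}
Section~\ref{sec:prelim} collects the background, and Section~\ref{sec:overview} outlines the algorithm.
Section~\ref{sec:forced} is about forced faces.
The reductions are described in Sections~\ref{sec:flatten} and~\ref{sec:narrow}.
Theorem~\ref{thm:kernel} is proved in Section~\ref{sec:irreducible}, and Theorem~\ref{thm:main} in Section~\ref{sec:summary}.

\section{Preliminaries}\label{sec:prelim}

Graphs are simple, except inside the constructions of Section~\ref{sec:flatten}.
By $N(U)$ we denote the set of vertices outside $U$ with a neighbor in $U$.

\heading{Colors and reductions.}
A \emph{colored graph} $G$ carries integers of magnitude $\calO(\|G\|)$ on its vertices and darts, and isomorphisms preserve them.
Colors can be encoded by gadgets of linear total size, so $\tau$ applies to colored graphs after a change of $C$.
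When we use strings as colors, we replace them by their lexicographic ranks.
Radix sort does this in time linear in the total length and the size of the alphabet~\cite{AHU}.
An object associated with a graph is \emph{invariant} if it is respected by all isomorphisms.

A \emph{reduction} is a linear-time algorithm $G\mapsto G'$ with the following properties.
\begin{itemize}
\item[(R1)] If $G\cong H$, then $G'\cong H'$.
\item[(R2)] An ordering of $V(G')$ is lifted in linear time to an ordering of $V(G)$. If $G\cong H$ and the ordered graphs $G'$, $H'$ are identical, then so are the ordered graphs $G$, $H$.
\item[(R3)] An automorphism of $G'$ is lifted in linear time to an automorphism of $G$. The lifts of any generating set, together with a set stored by the reduction, generate $\Aut(G)$.
\end{itemize}
A composition of reductions is a reduction, provided that the intermediate graphs have total size $\calO(\|G\|)$.
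An invariant construction in linear time is a reduction if it can be undone in linear time by reading the colors.
An algorithm that solves both problems for $G$ in linear time is regarded as a reduction to the empty graph.

\heading{Embeddings.}
We refer to~\cite{MT} for graphs on surfaces.
A cellular embedding is described by its \emph{flags}, the triangles of the barycentric subdivision, and by three involutions $\sigma_0,\sigma_1,\sigma_2$, which change the vertex, the edge and the face of a flag, respectively.
A \emph{corner} is an orbit of $\sigma_1$.
A \emph{minimum embedding} of a connected graph is a cellular embedding of least Euler genus, that is, one with the most faces.
The \emph{face-distance} is the distance in the graph that joins any two vertices on a common face.

The Euler genus of a compact surface with $c$ components and $b$ boundary circles is $2c-\chi-b$.
We use the following facts.
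\begin{itemize}
\item[(F1)] A graph with $n$ vertices and Euler genus $g$ has at most $3n+3g$ edges, and at most $2n+2g$ if it is bipartite.
\item[(F2)] The Euler genera of disjoint subsurfaces of $\Sigma$ sum to at most $\eg(\Sigma)$. Gluing two boundary arcs, or two boundary circles, raises the Euler genus by at most $2$.
\item[(F3)] A graph with $n$ vertices and Euler genus $g$ becomes planar after deleting $\calO(\sqrt{gn})$ vertices~\cite{Epp}. Deleting $\eps n$ further vertices leaves components of size bounded in terms of $\eps$~\cite{LT}.
\end{itemize}

\heading{Patches.}
By~\cite{KMS}, there is an absolute constant $h$ with the following property.
The $m$ triangles of a triangulated sphere can be partitioned into sets of at most $r$ triangles, so that $\calO(m/\sqrt r)$ edges lie between different sets and the complement of each set has at most $h$ components.

Let $\Delta$ be a simplicial triangulation of a closed surface.
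We call its vertices \emph{points}.
Take a set of triangles that is connected through common edges, and glue them along these edges only.
The resulting surface $P$ is a \emph{patch} if it has genus $0$ and between $1$ and $h$ boundary cycles.
Its interior is embedded in $\Delta$.
We write $\partial P$ for its set of boundary points.
Adding a \emph{cone point} over every boundary cycle gives a triangulated sphere $\hat P$.

\begin{lemma}\label{lem:division}
Consider triangulations with $\calO(n)$ triangles and Euler genus $o(n)$, as $n\to\infty$.
For every $\eps>0$ there is $r$ such that, for large $n$, all but $\eps n$ triangles can be partitioned into patches with at most $r$ triangles each and at most $\eps n$ boundary points in total.
\end{lemma}

\begin{proof}
Take $r$ large, and $\eps'$ much smaller than $\eps/r$.
By (F3), applied to the dual graph, we can delete $\eps'n$ triangles so that the edge-connected components of the rest have bounded size.
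By (F2), only $o(n)$ of them have positive genus.
Discard these, and discard a component without boundary if there is one.
Cone off the boundary cycles of the others and partition the resulting spheres as above.
Discard the sets containing a cone triangle, which loses at most $3\eps'nr$ triangles.
The edge-connected components of the remaining sets are patches, since each of their boundary cycles encloses a component of the complement of the set.
They have $\calO(n/\sqrt r)$ boundary edges in total.
\end{proof}

\begin{lemma}\label{lem:recursion}
For every $a$ there is $c$ with the following property.
Let $\Gamma$ be a planar graph and $Y_0\subseteq V(\Gamma)$.
Suppose that, for every $K\subseteq V(\Gamma)\setminus Y_0$, every vertex of $K$ is within distance $a\log(|N(K)|+2)$ of $N(K)$.
Then there is $X\supseteq Y_0$ with $|X|\le c|Y_0|$ such that every vertex is within distance $c$ of $X$, and $\Gamma-X$ has treewidth at most $c$.
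\end{lemma}

\begin{proof}
We split pairs $(K,Y)$ of disjoint sets with $N(K)\subseteq Y$, starting from $(V(\Gamma)\setminus Y_0,Y_0)$.
Put $b:=|Y|$.
Every vertex of $\Gamma[K\cup Y]$ is within distance $a\log(b+2)$ of $Y$, so this planar graph has treewidth $\calO(\sqrt b\log(b+2))$; see~\cite{DFHT}.
Suppose that $b$ exceeds a suitable constant $b_0$.
Then a set $Q$ of at most $b^{2/3}$ vertices separates the rest of $K\cup Y$ into parts $V_1,V_2$, each containing at most $2b/3$ vertices of $Y$.
Replace $(K,Y)$ by the two pairs $(K\cap V_i,(Y\cap V_i)\cup Q)$.

Each new value of $b$ is at most $3b/4$, and their sum is at most $b(1+2b^{-1/3})$.
Along any branch of the recursion the values of $b$ decrease geometrically, so the product of the factors $1+2b^{-1/3}$ is bounded.
Hence the union $X$ of the final sets $Y$ has size $\calO(|Y_0|)$.
Every other vertex lies in a final set $K$, which has at most $b_0$ neighbors.
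Both conclusions follow.
\end{proof}

\heading{Views and limits.}
Given a vertex $v$ and an integer $R$, mark all vertices reachable from $v$ by a path of length at most $R$ whose vertices all have degree at most $R$.
The \emph{$R$-view} of $v$ is the uncolored graph, rooted at $v$, formed by the edges incident with marked vertices, together with the marking.
It has bounded size and is found in constant time.

A \emph{low-genus sequence} is a sequence of $3$-connected graphs $G_k$ with $\|G_k\|/(\eg(G_k)+1)\to\infty$.
We write $n$ and $g$ for the order and the Euler genus of $G_k$.
By (F1), we have $\|G_k\|=\calO(n)$ and $g=o(n)$.
Passing to a subsequence, we always assume that the $R$-view of a uniformly random vertex converges in distribution, for every $R$.
The limiting views are consistent, and their union is a random rooted graph.
Its vertices that are marked in some view induce a connected locally finite graph $L$, the \emph{limit}.
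The other vertices are its \emph{hubs}.
The root lies in $L$ almost surely, since the average degree is bounded.

Marking is a symmetric relation, so $L$, together with its hubs, is unimodular.
We use two standard consequences~\cite{AL}.
A property that holds almost surely at the root holds almost surely at every vertex of $L$.
If $L$ is infinite, then almost surely no invariant rule selects a finite nonempty set of its vertices.

\begin{lemma}\label{lem:limit}
Almost surely, $L$ has at most two hubs, is infinite, and has at most two ends.
\end{lemma}

\begin{proof}
Suppose that there are three hubs with positive probability.
Then there are $R_0$ and $\delta>0$ such that, for every $R$ and all large $k$, the marked sets of $\delta n$ of the $R_0$-views have three neighbors of degree greater than $R$.
Choose $\delta'n$ disjoint sets among them, where $\delta'$ does not depend on $R$, and contract them.
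There are $\calO(n/R)$ vertices of degree greater than $R$.
So (F1) gives $3\delta'n\le2\delta'n+\calO(n/R)+2g$, which is false for large $R$.

A finite $L$ with at most two hubs would contradict the $3$-connectivity of $G_k$.
Finally, delete from $G_k$ a planarizing set of size $o(n)$, and all vertices whose degree exceeds a slowly growing bound.
The resulting planar graphs converge to $L$ in the sense of~\cite{BS}.
Such a limit has at most two ends~\cite[Section~4.1]{AHNR}.
\end{proof}

We call $L$ \emph{narrow} if there is $t$ such that every finite set of vertices of $L$ lies in a finite set with at most $t$ neighbors in $L$.
By Menger's theorem, this means that the number of disjoint rays in $L$ is bounded.

\section{Overview of the algorithm}\label{sec:overview}

The algorithm works in rounds on a $3$-connected graph $G$.
A reduction \emph{finishes} $G$ if its output has size at most $C_0(\eg(G)+1)$, where $C_0$ is the absolute constant of Lemma~\ref{lem:map}.
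It is \emph{$\eta$-successful} on $G$ if it finishes $G$, or if it outputs a $3$-connected graph $G'$ with $\eg(G')\le\eg(G)$ and $\|G'\|\le(1-\eta)\|G\|$.
We need finitely many reductions, one of which succeeds whenever $\|G\|$ is much larger than the genus.
If there were no such list, there would be a low-genus sequence on which every reduction fails.
We look at its limit.

\heading{Narrow limits.}
If the limit is narrow, then a local rule selects many disjoint pieces with few neighbors.
Symmetry may make it impossible to cut a long piece invariantly, so the pieces may be large, but they have bounded width.
The reduction \Strands{} replaces each of them by a small minor with the same symmetries on its boundary.
If a piece closes up into a ring, then it is the whole graph, and \Ring{} finishes.

\heading{Other limits.}
Otherwise, all vertices far from a small set $X$ have forced faces.
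The reduction \Flatten{} rebuilds the forced regions so that every vertex comes close to $X$.
This may enlarge the graph by a constant factor.
However, the result has bounded treewidth after deleting $\eps n$ vertices, and the narrow reductions then shrink it to size $\calO(\eps n+g)$.
If all faces are forced, then the graph is a map, and \Map{} finishes.

\section{Forced faces}\label{sec:forced}

An \emph{extension} of a view is a finite connected graph that contains it and has no further edges at the marked vertices.
A vertex $v$ is \emph{$R$-forced} if its $R$-view contains cycles which are exactly the boundaries of the faces at $v$, in every minimum embedding of every extension.
For fixed $R$, this property and the cycles can be read from a finite table.
The goal of this section is the following.

\begin{proposition}\label{prop:forced}
There is an absolute constant $d$ with the following property.
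Let $G_k$ be a low-genus sequence whose limit is almost surely not narrow, and fix minimum embeddings of the graphs $G_k$.
For every $\eps>0$ there is $R$ such that, for large $k$, all vertices that are not $R$-forced lie within face-distance $d$ of a set of at most $\eps n$ vertices.
\end{proposition}

\subsection{Two embeddings of a patch}

Let $G$ be a $3$-connected graph with a minimum embedding $\Pi$, and let $\Delta$ be the second barycentric subdivision of $\Pi$.
It is simplicial, and every point of a closed face of $\Pi$ is within distance $2$ of the center of the face.
A patch $P$ of $\Delta$ is \emph{plain} if its interior contains no noncontractible simple closed curve that meets $G$ only in at most two vertices.
In this subsection $P$ is plain, and distances are measured in $P$.

A face $f$ of $\Pi$ is \emph{deep} if its center lies in $P$, at distance at least $7$ from $\partial P$.
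Its \emph{ball} is the set of points within distance $6$ of the center.
Let $K_f$ be the union of the boundaries of all faces that meet the closed face $f$.
All points of $K_f$ lie in the ball of $f$.

\begin{lemma}\label{lem:witness}
A deep face $f$ is bounded by a cycle $\partial f$, and this cycle bounds a face in every planar embedding of $K_f$.
\end{lemma}

\begin{proof}
A simple closed curve in the interior of $P$ that meets $G$ only in at most two vertices is contractible.
By $3$-connectivity, one of its sides contains no vertex.
Apply this to curves through one or two faces.
It follows that every face meeting $f$ is bounded by a cycle, and that every such face other than $f$ meets $f$ in one vertex or one edge.
In particular, $\partial f$ has no chord.
Deleting the vertices of $\partial f$ from the other boundaries leaves nonempty paths, and the paths of consecutive faces around $f$ share a vertex.
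So $K_f-V(\partial f)$ is connected.
In a planar embedding it lies on one side of $\partial f$, and the other side is a face.
\end{proof}

Let $G_P$ be the subgraph formed by the edges of those flags that contain a triangle of $P$.
A \emph{context} is a connected graph $G'\supseteq G_P$ that has no further edges at the vertices interior to $P$, together with a minimum embedding $\Pi'$ in a surface $\Sigma'$.

Fix a context.
A deep face $f$ is \emph{good} if $\partial f$ bounds a face of $\Pi'$, and \emph{bad} otherwise.
The graph $K_f$ contains all edges at the vertices of $f$.
So, by Lemma~\ref{lem:witness}, if $f$ is bad, then $\Pi'$ induces an embedding of $K_f$ of positive Euler genus.

Let $T$ consist of the balls of all bad faces and of all points within distance $9$ of $\partial P$.
Every triangle at a point outside $T$ lies in a good face.
The union of the closed good faces is common to both surfaces, so anything drawn in the open star of such a point can also be drawn in $\Sigma'$.
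For $A\subseteq T$, let $\nu(A)$ be the largest number of disjoint balls of bad faces contained in $A$.

\begin{lemma}\label{lem:exchange}
Let $A\subseteq T\setminus\partial P$ be connected, and put $S:=N(A)\cap T$.
Then $\nu(A)\le c_1|S|$, where $c_1:=6h+24$.
\end{lemma}

\begin{proof}
\emph{Case 1: $S=\emptyset$.}
Then $A$ is a component of $P[T]$, and it has no point within distance $9$ of $\partial P$.
Suppose that it contains the center of a bad face.
Let $U$ and $\Omega$ be the sets of vertices and of flags of the bad faces with center in $A$, and let $J$ be the union of their graphs $K_f$.
Every other face at a vertex of $U$ is good.

For each edge of $J$, identify its two sides in $\Pi$ with its two sides in $\Pi'$ so that good faces correspond.
The two embeddings now share $\sigma_0$ and $\sigma_2$, and their involutions $\sigma_1$ and $\sigma_1'$ agree on the flags of good faces.
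Hence $\Omega$ is a union of faces in both embeddings, say of $p$ faces of $\Pi$ and of $p'$ faces of $\Pi'$.

The embedding of $J$ induced by $\Pi$ is planar.
Replacing $\sigma_1$ by $\sigma_1'$ at the vertices of $U$ changes its number of faces by $p'-p$.
The result is not planar, by Lemma~\ref{lem:witness}, so $p'<p$.
But then replacing $\sigma_1'$ by $\sigma_1$ at the vertices of $U$ increases the number of faces of $\Pi'$.
This is a contradiction.

\emph{Case 2: $S\ne\emptyset$.}
Call a component of $\hat P-(A\cup S)$, and each of its points, \emph{outer} if the component contains a cone point.
There are at most $h$ outer components.
The points that are neither outer nor in $S$ are \emph{inner}.
They include $A$, and they are interior to $P$.
If an inner point is adjacent to an outer point, then the first is in $A$ and the second is not in $T$.

Let $s\in S$ and let $C$ be an outer component.
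We claim that the neighbors of $s$ in $C$ are consecutive around $s$.
Otherwise there are two gaps between them.
The first point of each gap is adjacent to $C$, so it lies in $A\cup S$.
A cycle in $C\cup\{s\}$ separates these two points.
This is impossible, since $(A\cup S)\setminus\{s\}$ is connected.

Consequently, the inner neighbors of $s$ form at most $h+|N(s)\cap S|$ maximal intervals around $s$.
By planarity, the total number of these intervals, over all $s\in S$, is at most $q:=(h+6)|S|$.

Let $D$ be the union of the dual $2$-cells of the inner points.
It is a compact surface of genus $0$, and its boundary crosses $G$ transversally.
Each of the intervals gives an arc of $\partial D$, which we call a \emph{gate} of $s$; if it is a whole circle, we open it at a point outside $G$.
The edges of $G$ that cross a gate of $s$ continue by half-edges of $\Delta$ to $s$.
We call these half-edges \emph{stubs}.

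The rest of $\partial D$ runs between $A$ and the outer points.
We call its components \emph{seams}.
At most $q$ seams are arcs.
A seam that is a circle has $A$ on one side and a single outer component on the other.
Two disjoint circles in the sphere cannot both run between the same two connected sets.
So at most $h$ seams are circles.

Let $G^{\rm out}$ be obtained from the topological graph $G'$ by removing the part in the interior of $D$ and the stubs, while keeping the points of $S$.
The seams lie in open stars of points outside $T$, so we can draw them in $\Sigma'$.
There they meet $G'$ at the same points as before, and $G^{\rm out}$ leaves them on the outer side only.
Let $\Sigma^{\rm out}\subseteq\Sigma'$ be a thin neighborhood of $G^{\rm out}$ and the seams, taken on the outer side of the seams, so that the seams lie on its boundary.
It avoids $\nu(A)$ disjoint graphs $K_f$ with $f$ bad.
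By (F2),
$$\eg(\Sigma^{\rm out})+\nu(A)\le\eg(\Sigma')=\eg(G').$$

Now glue $D$ to $\Sigma^{\rm out}$ along the seams.
For every gate of a point $s$ that has stubs, attach a band from the gate to the boundary of $\Sigma^{\rm out}$ next to $s$, and draw the stubs side by side through the band.
The resulting surface contains $G'$.
We have made at most $2q+h$ gluings, so $\eg(G')\le\eg(\Sigma^{\rm out})+4q+2h$ by (F2).
Thus $\nu(A)\le4q+2h\le c_1|S|$.
\end{proof}

\begin{lemma}\label{lem:growth}
Let $x\in T$, and let $Y$ be a set of $b$ points that meets every path in $P[T]$ from $x$ to $\partial P$.
Then $P[T]$ contains a path of length $\calO(\log(b+2))$ from $x$ to $Y$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:exchange}, every component of $P[T]$ meets $\partial P$.
So the distance $\rho$ from $x$ to $Y$ in $P[T]$ is finite.
The distance from $x$ to $\partial P$ in $P[T]$ is at least $\rho$.
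For $j<\rho$, let $A_j$ be the set of points within distance $j$ of $x$ in $P[T]$.
Let $\kappa_j$ be the least size of a subset of $T\setminus A_j$ that meets all paths from $A_j$ to $\partial P$ in $P[T]$.
Delete such a subset and apply Lemma~\ref{lem:exchange} to the component containing $A_j$.
This gives
\begin{equation}\label{eq:cut}
\nu(A_j)\le c_1\kappa_j\le c_1b.
\end{equation}

Suppose that $j+32<\rho$.
By Menger's theorem, $P[T]$ has $\kappa_j$ paths from $A_j$ to $\partial P$ that are disjoint outside $A_j$.
At least $\kappa_j/h$ of them end on the same boundary cycle.
Extended to its cone point, they are cyclically ordered in the sphere $\hat P$.
On each of them choose a point of $A_{j+20}\setminus A_{j+19}$.
This point is at distance greater than $9$ from $\partial P$, so it lies in the ball of a bad face.
This ball is contained in $A_{j+32}\setminus A_j$.

If two of these balls meet, then the corresponding points are joined by a path of length at most $24$ that avoids $A_j$ and the cone point.
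This path must meet all the paths lying between the two, in one of the two directions.
So the two paths are at most $24$ apart in the cyclic order.
We can therefore choose $\kappa_j/(49h)$ disjoint balls, and~\eqref{eq:cut} gives
$$\nu(A_{j+32})\ge\Big(1+\frac1{49hc_1}\Big)\nu(A_j).$$
If $\rho>12$, then $\nu(A_{12})\ge1$.
Comparing with~\eqref{eq:cut}, we get $\rho=\calO(\log(b+2))$.
\end{proof}

Let $W$ be the union of the sets $T$ over \emph{all} contexts.
If a vertex of $G$ in $P$ is not in $W$, then all its faces are good in every context.

\begin{lemma}\label{lem:patch}
All points of $W$ lie within distance $d$ of a set of at most $d|\partial P|$ points, where $d$ is an absolute constant.
\end{lemma}

\begin{proof}
Apply Lemma~\ref{lem:recursion} to $\Gamma=P[W]$ and $Y_0=\partial P$.
To check its hypothesis, let $x\in K\subseteq W\setminus\partial P$, and take a context with $x\in T$.
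The neighborhood of $K$ in $\Gamma$ meets every path in $P[T]$ from $x$ to $\partial P$, so Lemma~\ref{lem:growth} applies.
\end{proof}

\subsection{From patches to views}

\begin{proof}[Proof of Proposition~\ref{prop:forced}]
It suffices to find a set of size $\calO(\eps n)$.
Apply Lemma~\ref{lem:division} to the second barycentric subdivision of $G_k$, and let $r$ bound the size of the patches.

\emph{Step 1: only $o(n)$ patches are not plain.}
Otherwise, for some $\delta>0$ and infinitely many $k$, there are $\delta n$ disjoint noncontractible curves, each meeting $G_k$ in one or two vertices.
Cutting along them creates no discs.
By Euler's formula, all but $\calO(g)$ of the curves then have an annulus on each of two sides.
Fix $\ell$.
All but $o(n)$ of the curves have $\ell+1$ consecutive annuli on each side.
For at least half of these curves, the $2\ell+2$ annuli contain $\calO(\ell/\delta)$ vertices.

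Let $v$ be a vertex on such a curve.
The vertices strictly between the two extreme curves include all vertices within distance $\ell$ of $v$.
They form a set of bounded size with at most four neighbors.
So, with probability at least $\delta/3$, the vertices within distance $\ell$ of the root of $L$ lie in a finite set with at most four neighbors.
These events decrease with $\ell$.
Hence $L$ is narrow with positive probability, a contradiction.

\emph{Step 2: few corners are crowded.}
Let $q\ge r$, and call a vertex or a face \emph{large} if its degree exceeds $q$, and \emph{small} otherwise.
There are $\calO(n/q)$ large vertices and faces.
A corner at a large vertex is \emph{crowded} if its face is large or has another corner at a large vertex.
We claim that there are $\calO(n/q+g+1)$ crowded corners.

It suffices to consider the faces with at least two corners at large vertices.
In each of them, join cyclically consecutive such corners by disjoint arcs, using a single arc if there are just two.
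This gives an embedded multigraph on the large vertices.
Consider its regions that are discs with at most two sides.
By $3$-connectivity, at most one of them contains a vertex of $G_k$.
Each of the others contains an edge joining two large vertices, and there are $\calO(n/q+g)$ such edges by (F1).
Euler's formula now bounds the number of arcs by $\calO(n/q+g+1)$, and the claim follows.

\emph{Step 3.}
Discard the patches that are not plain, and those that contain a triangle from a flag of a crowded corner.
For large $q$, this loses at most $\eps n$ triangles.

Let $P$ be a remaining patch.
Every edge of $G_P$ has a small end.
Two adjacent triangles of $P$ lie in flags that have the same edge or form a corner.
If this corner is at a large vertex, then it is not crowded, and the small ends of its two edges are joined around the face by at most $q$ small vertices.
So all small vertices of $G_P$ are joined by paths of length at most $R:=r(q+2)$ through small vertices.
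The vertices interior to $P$ are small.
Therefore the $R$-view of each of them contains $G_P$ and marks all of them.
Every extension of this view, with any minimum embedding, is a context.
Hence every interior vertex outside $W$ is $R$-forced.

Take the sets given by Lemma~\ref{lem:patch}, and add all vertices that are not interior to a remaining patch.
These are $\calO(\eps n)$ points.
Replace every point by a vertex of the smallest closed cell of the embedding that contains it.
This maps adjacent points to vertices on a common face, so distances turn into face-distances.
\end{proof}

\section{From forced faces to small treewidth}\label{sec:flatten}

We use two operations on an embedded colored multigraph.
Both act on a set $Z$ of vertices and need the embedding only at $Z$.
The other vertices are \emph{kept}.

\heading{Blowing up.}
Replace every vertex of $Z$ by its flags.
Join each flag $x$ to $\sigma_ix$ by an edge of color $i$, for $i=0,1,2$.
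If $\sigma_0x$ belongs to a kept vertex, join $x$ to that vertex instead.
A flag gets a new color recording the colors of its vertex and its dart.
Thus a vertex of $Z$ becomes a cycle bounding a new face, and an edge at $Z$ becomes two edges on a new face.
The result lies in the same surface, and its embedding at the new vertices is known.

\heading{Contracting.}
After blowing up, suppose that some flags are declared \emph{roots}, with at least one in each component formed by the flags.
Every other flag $x$ chooses as its parent the flag $\sigma_ix$ that is closer to the roots, with the least possible $i$.
There are no ties, so this forest is invariant if the roots are.
The flags of each tree are numbered invariantly by a search that follows the edge colors.
Contract every tree.
Color the new vertex by a description of its tree, and add to the color of each dart the number of the flag that it came from.

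\smallskip
Both operations take linear time, and both can be undone by reading the colors.

\subsection{Some vertex is not forced}

\reduction{$\Flatten_R(G)$}{A $3$-connected graph with a vertex that is not $R$-forced.}{A $3$-connected graph $G'$ with $\eg(G')\le\eg(G)$ and $\|G'\|=\calO(\|G\|)$.}

Let $Z$ be the set of vertices at face-distance greater than $d$ from all vertices that are not $R$-forced.
It is found by a search through the faces of the forced vertices, so it is the same for all minimum embeddings.
Blow up $Z$.
Contract, taking as roots the flags adjacent to kept vertices.
Then blow up the new vertices, and blow up the new vertices once more.

\begin{lemma}\label{lem:flatten}
$\Flatten_R$ is a reduction with the stated output.
Suppose that, in a minimum embedding of $G$, all vertices that are not $R$-forced lie within face-distance $d$ of a set $X$.
Then $G'$ has an embedding in the same surface in which all vertices lie within face-distance $2d+4$ of $X\setminus Z$.
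\end{lemma}

\begin{proof}
The set $Z$ and the faces at $Z$ are invariant, and all four steps can be undone.
So we have a reduction.
The faces at $Z$ belong to every minimum embedding, so all steps can be carried out in its surface.
Each step multiplies the size by at most a constant.

Let $G_3$ be the graph after the third step.
It has no loops and its new vertices have degree $3$, so $G'$ is simple.
If $Y$ is a set of at most two kept vertices, then $G-Y$ is connected, and hence so are $G_3-Y$ and $G'-Y$.
Deleting one flag from a blow-up leaves every cycle connected and leaves a copy of every edge.
Therefore $G_3$ is $2$-connected, and $G'$ stays connected after deleting a flag and a kept vertex.

Now delete two flags from $G'$.
If they lie on different cycles, then at most one edge of $G_3$ loses both copies.
If they lie on the cycle of one vertex $v$, then $G_3-v$ is connected and every other flag of $v$ has a neighbor off this cycle.
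In both cases the graph stays connected.
So $G'$ is $3$-connected.

Every kept vertex reaches a vertex that is not forced, and from there a vertex of $X$, in at most $2d$ steps across faces.
All vertices on the way are kept, and kept vertices on a common face remain on a common face.
After the contraction, every new vertex is adjacent to a kept vertex.
Each further blow-up at most doubles the face-distance to the kept vertices.
\end{proof}

\begin{lemma}\label{lem:modulator}
There is an absolute constant $c_2$ with the following property.
Let $G_k$ be a low-genus sequence whose limit is almost surely not narrow.
For every $\eps>0$ there is $R$ such that, for large $k$, either all vertices of $G_k$ are $R$-forced, or $\Flatten_R(G_k)$ has treewidth at most $c_2$ after deleting at most $\eps n$ vertices.
\end{lemma}

\begin{proof}
Take $R$ and $X$ from Proposition~\ref{prop:forced}, and embed $\Flatten_R(G_k)$ as in Lemma~\ref{lem:flatten}.
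In its second barycentric subdivision, every point is within an absolute constant distance of $X\setminus Z$.
Apply Lemma~\ref{lem:division}.
Then apply Lemma~\ref{lem:recursion} to each patch $P$, with $Y_0$ consisting of $\partial P$ and the points of $X\setminus Z$ in $P$.
Delete the resulting sets and the points of the uncovered triangles.
This removes $\calO(\eps n)$ points and leaves bounded treewidth, with absolute constants.
A deleted point inside an edge of the graph is replaced by an end of that edge.
Finally, rescale $\eps$.
\end{proof}

\subsection{All vertices are forced}

This case is the setting of~\cite{KMNZ}.
We need a canonical labeling and a time bound independent of the genus, so we give a direct argument.

\reduction{$\Map_R(G)$}{A $3$-connected graph all of whose vertices are $R$-forced.}{A graph of size at most $C_0(\eg(G)+1)$.}

\begin{lemma}\label{lem:map}
Such a reduction exists, with an absolute constant $C_0$.
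\end{lemma}

\begin{proof}
The forced faces form an invariant minimum embedding.
Blowing up all vertices gives its colored \emph{flag graph} $\Phi$.
We describe one step on a flag graph with $m$ flags and Euler genus $\gamma$.
If $m$ is at most a suitable constant times $\gamma+1$, then we output $\Phi$ with its edges subdivided.

Otherwise, add to the color of every flag the numbers $p$ and $q$ of flags at its vertex and in its face.
Repeatedly append to the color of each flag $x$ the colors of $\sigma_0x,\sigma_1x,\sigma_2x$.
Within $100$ iterations, either there are more than $100$ color classes, or the partition is stable.

\emph{Case 1: there are more than $100$ classes.}
Contract, taking the first of the smallest classes as the roots.
If there is only one root, then a search from it gives a canonical labeling, and the group is trivial.
Otherwise, we get an embedded multigraph with at most $m/100$ vertices, in which the darts at each vertex have distinct colors.

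Delete the loops and record the pairs of their dart colors at their vertices.
For adjacent $u$ and $v$, keep only the $uv$-edge with the least dart at $u$ and the one with the least dart at $v$.
Record on their darts the sorted list of the color pairs of all $uv$-edges.
The colors of the induced map determine $\Phi$.
Its Euler genus is at most $\gamma$, and by (F1) it has at most $24(m/100+\gamma)\le m/2$ flags.
We repeat the step on its flag graph.

\emph{Case 2: the partition is stable and has at most $100$ classes.}
All classes have the same size.
So $(2-\gamma)/m$ is the average of $1/p+1/q-1/4$ over the classes.
Sums of boundedly many unit fractions contain no infinite increasing sequence, and each number has finitely many representations as such a sum.
If the average is negative, then it is bounded away from $0$, so $m=\calO(\gamma)$, which we have excluded.
Thus $\gamma\le2$.

Let $\tilde\Phi$ be the flag graph of the universal cover, let $\Gamma$ be its group of color-preserving automorphisms, and let $\Lambda\le\Gamma$ be the deck group.
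The closed walks of $\tilde\Phi$ are generated by the cycles around vertices, edges and faces, and the lengths of these cycles are determined by the colors.
So $\Gamma$ acts regularly on every color class; compare~\cite{Dre}.
Fix a flag $\tilde x$ of the first color.
For $\alpha,\beta\in\Gamma$, the projections of $\alpha\tilde x$ and $\beta\tilde x$ lie in the same orbit of $\Aut(\Phi)$ if and only if $\alpha^{-1}\Lambda\alpha=\beta^{-1}\Lambda\beta$.

It suffices to select one orbit invariantly.
Indeed, a search from any of its flags gives a canonical labeling.
Moreover, $\Aut(\Phi)$ acts regularly on the orbit, and two searches write out the automorphism taking one flag to another.

If $\gamma<2$, then $\Gamma$ is a finite group acting on the sphere, and we may take the action to be orthogonal.
The group $\Lambda$ is trivial or generated by the antipodal map, so it is central.
Hence the first color class is an orbit.

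If $\gamma=2$, then there are finitely many possibilities for $\tilde\Phi$, up to the names of the colors.
In each of them $\Gamma$ is a plane crystallographic group, and we fix a representation by integer affine maps.
The group $\Lambda$ has a lattice of translations of index at most two.
Its \emph{normal form} consists of the Hermite basis of this lattice and, if there is another coset, of its representative reduced modulo the lattice.

Lift a spanning tree of $\Phi$.
This gives an element $\alpha_x$ for every flag $x$ of the first color, and $\calO(m)$ generators of $\Lambda$, all with coefficients $\calO(m)$.
Insert the generators into the normal form one by one.
A membership test takes constant time, and the subgroup grows only $\calO(\log m)$ times.
There are boundedly many linear parts, so the normal form of each $\alpha_x^{-1}\Lambda\alpha_x$ is then found in constant time.
The flags with the least normal form are the required orbit.
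\end{proof}

\section{Narrow graphs}\label{sec:narrow}

\subsection{Strands and rings}

A \emph{$(t,w)$-strand} is a connected set $U$ with at most $t$ neighbors, called \emph{terminals}, and with a partition into \emph{levels} $B_1,\dots,B_s$.
We require that each level is incident with at most $w$ edges, and that the set $F_i$ of edges between $B_1\cup\dots\cup B_i$ and the later levels has at most $w$ elements.
Both $t$ and $w$ are constants.

\heading{Sweeps.}
Fix an ordering of the terminals.
Orderings of $F_{i-1}$, $B_i$ and $F_i$ determine a \emph{letter}.
It lists the colors in $B_i$ and the colored edges at $B_i$, with their ends in $B_i$ or among the terminals and their positions in $F_{i-1}$ and $F_i$.
It also lists the positions of the edges common to $F_{i-1}$ and $F_i$.
Given a nonempty set $\Omega$ of orderings of $F_{i-1}$, we find in constant time the least letter that can be formed with one of them, and the set $\Omega'$ of orderings of $F_i$ with which this letter is attained.

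A \emph{sweep} repeats this step for $i=1,\dots,s$.
It finds the least word of letters, and backtracking gives orderings that realize it.
This is a canonical labeling of the strand, with its levels and ordered terminals.
The automorphisms fixing the terminals correspond to the other realizations of the word.
A backward pass finds the orderings of each $F_i$ from which the word can be completed.
For each $i$ and each ordering of $B_i$ and $F_i$, we thus store one realization that first deviates from the chosen one in this way, if there is any.
These are coset representatives for a chain of stabilizers, so they generate the group.

\reduction{$\Strands(G)$}{A $3$-connected graph with an invariant family of disjoint, pairwise nonadjacent $(t,w)$-strands.}{A $3$-connected minor, in which every strand with more than $\varphi(t)$ vertices is replaced by at most $\varphi(t)$ vertices.}

\begin{lemma}\label{lem:strands}
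Such a reduction exists, for a function $\varphi$ that does not depend on $w$.
\end{lemma}

\begin{proof}
A \emph{piece} is the colored graph formed by the edges at a connected set, with its at most $t$ neighbors numbered and uncolored.
Two pieces have the same \emph{type} if they have the same number of terminals, their automorphisms induce the same permutation group on the terminals, and exchanging them in any graph does not affect $3$-connectivity.
Here automorphisms preserve the set of terminals and ignore the numbering.
There are finitely many types, since $3$-connectivity is expressible in monadic second-order logic~\cite{Cou}.

Graphs with $t$ roots are well-quasi-ordered by rooted minors~\cite{RS}.
So each type has a finite list of members such that every piece of that type contains one of them as a rooted minor, with colors ignored.
Let $\varphi(t)$ bound the orders of all listed pieces.

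Regard the levels of a strand as part of its colors, and sweep it for every ordering of the terminals.
Number the terminals by an ordering that gives the least word.
These orderings form a coset of the induced group, so we also know that group.
The levels give a path-decomposition of bounded width.
Hence we can find the type, and the first listed piece of that type that is a rooted minor, in linear time~\cite{Cou}.
Substitute this piece, and give its non-terminal vertices new colors that also record the rank of the least word.
The result is a $3$-connected minor of $G$.

The old and the new piece induce the same group, so the choice of the numbering does not matter.
This gives (R1).
The new pieces are the components formed by the newly colored vertices.
When $G\cong H$, an isomorphism $G'\to H'$ therefore matches pieces with equal words, and it takes an optimal numbering of the terminals to an optimal one.
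So the isomorphisms $G\to H$ and $G'\to H'$ induce the same maps on the untouched vertices and on the set of pieces.

For (R2), list the untouched vertices first and then the strands, in the order of the first vertices of their replacements.
Order each strand by a sweep with the induced order of its terminals.
For (R3), lift automorphisms by sweeps, and store generators of the automorphisms of each strand that fix its terminals.
\end{proof}

A \emph{ring} consists of a set $H$ of at most two vertices, a partition of the other vertices into sets $B_i$, and edge sets $F_i$, for $i\in\mathbb Z_s$.
We require that the edges from $B_i$ to the other sets $B_j$ are exactly those in the symmetric difference $F_{i-1}\triangle F_i$.
We also require that $|F_i|$ and the number of edges at $B_i$ are bounded by a constant.

\reduction{$\Ring(G)$}{A graph with a ring that is invariant up to rotation and reflection.}{The empty graph.}

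\begin{lemma}\label{lem:ring}
Such a reduction exists.
\end{lemma}

\begin{proof}
We treat $H$ as the set of terminals.
An edge between $B_i$ and $B_j$ belongs to the sets $F_l$ along exactly one of the two arcs between them.
So the letters around the ring determine the graph, apart from the subgraph on $H$.
A \emph{start} consists of a direction, an ordering of $H$, an index $i$ and an ordering of $F_i$.
One sweep that begins and ends with this ordering gives a canonical labeling of $G$ with this start, and it stores generators of the stabilizer of the start.
We must reduce the number of starts to a constant.

Fix a direction and an ordering of $H$.
A \emph{state} is a pair $(i,\Omega)$, where $\Omega$ is a nonempty set of orderings of $F_i$.
One step of the sweep gives each state a letter and a successor.
There are $\calO(s)$ states, and every cycle of the successor map has length divisible by $s$.
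So there are boundedly many cycles.
On each cycle, find the states $z_0,z_1,\dots$, in cyclic order, at which the least rotation of its word begins.
This takes linear time~\cite{Boo}.
The starts at the indices of these states, over all cycles, directions and orderings of $H$, form an invariant set $\mathcal S$.

For $z_j=(i,\Omega)$, choose orderings that realize its first $s$ letters.
They order $F_i$ twice, say by $o\in\Omega$ and by $o'$.
The pair $(G,z_j)$ is determined up to isomorphism by these letters, which do not depend on $j$, and by $o'$ and $\Omega$ expressed relative to $o$.
The latter data take at most a constant number $K$ of values.
So some automorphism maps $z_a$ to $z_b$, with $0\le a<b\le K$.
It commutes with the successor map, and hence it maps every $z_j$ to $z_{j+b-a}$.

We therefore sweep only from the starts at $z_0,\dots,z_K$ of each cycle.
These meet every orbit on $\mathcal S$, so the least result is canonical.
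Take their stabilizers, and one automorphism for every two of them with equal results.
The group so generated contains the shifts above.
Thus it has the same orbits on $\mathcal S$ as $\Aut(G)$ and contains a stabilizer, so it is $\Aut(G)$.
\end{proof}

\subsection{Finding strands by local rules}

\begin{proposition}\label{prop:narrow}
There is a countable family of \emph{narrow reductions}, each of which maps every $3$-connected graph to a $3$-connected minor or to the empty graph, with the following property.
If the limit of a low-genus sequence $G_k$ is narrow with positive probability, then for some $\eta>0$ one of them is $\eta$-successful on $G_k$ for all large $k$.
\end{proposition}

\begin{proof}
Each reduction will be specified by a finite table on views, so the family is countable.
By Lemma~\ref{lem:limit}, one of the following cases has positive probability.

\emph{Case 1: $L$ is narrow and has one end.}
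Almost surely, every view of every vertex of $L$ occurs at the root with positive probability.
Fix such an $L$, and let $t_0$ be its largest number of disjoint rays.
By Carmesin, Lehner and M\"oller~\cite[Theorem~1.1 and Section~3]{CLM}, $L$ has an $\Aut(L)$-invariant family of finite connected sets with $t_0$ neighbors each.
The family has arbitrarily large members, and any two members are nested, or disjoint and nonadjacent.
Put $t:=t_0+2$, and take a member $U$ with $|U|>\varphi(t)$ and a vertex $u\in U$.

Say that two sets \emph{touch} if they meet or are adjacent.
There are finitely many pairs $(u',U')$, with $u'\in U'$, such that $U'\ne U$ is a connected set of size $|U|$ in $L$ that touches $U$.
No automorphism of $L$ maps $(u,U)$ to such a pair.
By K\"onig's lemma, there is $R_1$ such that no isomorphism of $R_1$-views does so either.
We take $R_1$ so large that $U$ is marked in the $R_1$-view of $u$, and put $R:=R_1+2|U|$.

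In a graph $G$, select the images of $U$ under all isomorphisms from the $R$-view of $u$ to $R$-views in $G$.
Suppose that two selected sets, coming from vertices $v_1$ and $v_2$, touch.
Then the $R_1$-view of $v_2$ lies inside the $R$-view of $v_1$.
Pulling it back to $L$ shows that the two sets are equal.
So the selected sets form an invariant family of disjoint nonadjacent strands, each with one level and at most $t$ terminals.
There are $\Omega(n)$ of them in $G_k$, and \Strands{} shrinks each of them.

\emph{Case 2: $L$ has two ends.}
Let $\kappa$ be the least size of an edge cut separating the ends.
We restrict to a value of $\kappa$ that has positive probability.
First we find invariant nested cuts, by the argument of Dunwoody and Kr\"on~\cite{DK}.

Consider the sets $A$ that contain the first end but not the second and are left by exactly $\kappa$ edges of $L$.
They are closed under union and intersection, by submodularity.
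Both $A$ and its complement are connected, and every edge lies in finitely many of these cuts~\cite{TW}.
A set incomparable with $A$ has a cut edge in any connected subgraph containing the cut of $A$.
So the number $\mu(A)$ of such sets is finite.

Let $A$ and $A'$ be incomparable.
A set comparable with one of them is comparable with $A\cap A'$ or with $A\cup A'$, and a set comparable with both is comparable with both.
Counting $A$ and $A'$ themselves, we get
$$\mu(A\cap A')+\mu(A\cup A')<\mu(A)+\mu(A').$$
Thus the sets that minimize $\mu$ form a chain.
Any two of them differ by a finite set, and by unimodularity the chain has no first or last member.
So it has the form $(A_i)_{i\in\mathbb Z}$.
No edge lies in infinitely many of the cuts, so the finite sets $B_i:=A_i\setminus A_{i-1}$ partition $L$.
Let $F_i$ be the cut of $A_i$, and let $H$ be the set of hubs.
Assign to each $v\in B_i$ the triple $(B_i,\{F_{i-1},F_i\},H)$.
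This does not depend on the order of the ends.

We now describe the reduction, with parameters $R_0\le R$.
A table assigns to the $R$-view of $v$, invariantly, either nothing or a triple $(B,\{F,F'\},H)$ inside the $R_0$-view.
Here $B\ni v$ is marked in the $R_0$-view, $F\ne F'$ are sets of $\kappa$ edges, and $H$ consists of at most two vertices of degree greater than $R_0$.
Moreover, the edges leaving $B$, other than those to $H$, are exactly $F\triangle F'$.
A \emph{block} is a triple assigned to all vertices of its set $B$.
Link two blocks through a common cut if they have the same $H$ and no third block has this cut.
The blocks then form paths and cycles.

The union of a cycle has no neighbors outside $H$.
By $3$-connectivity it is a ring of the whole graph, and we apply \Ring.
Otherwise, consider a path $B_1,\dots,B_s$ with cuts $F_0,\dots,F_s$.
The edges leaving its union, other than those to $H$, are $F_0\triangle F_s$.
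Remove from the union the at most $2\kappa$ vertices incident with these edges, and give $B_i$ the level $\min(i,s+1-i)$.
The components of what remains, with empty levels omitted, are strands with at most $t:=2\kappa+2$ terminals.
Over all paths, they are invariant, disjoint and nonadjacent.
We apply \Strands.

It remains to choose the table.
The vertices within distance $\varphi(t)+2$ of the root of $L$ lie in finitely many consecutive sets $B_i$.
Choose $R_0$ so that, with positive probability, the triples of all vertices in these sets fit in their $R_0$-views.
Let the \emph{true value} of a vertex be its triple if it fits, and nothing in all other cases.
The table returns the value whose conditional probability, given the $R$-view, exceeds $1/2$, and nothing if there is none.
By martingale convergence, almost surely it returns the true value for all large $R$, at the root and hence at each vertex.

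The blocks and links in question depend on the values at finitely many vertices.
So, for some $R$, there is an event of positive probability, determined by a single view, on which the root lies in a strand with more than $\varphi(t)$ vertices or in a ring.
Hence either \Ring{} applies to $G_k$, or \Strands{} removes $\Omega(n)$ vertices.
\end{proof}

\section{Irreducible graphs}\label{sec:irreducible}

\begin{lemma}\label{lem:shrink}
There are a constant $C_1$ and a reduction that maps every $3$-connected graph $G$ to the empty graph or to a $3$-connected minor $G'$, with the following property.
Whenever $G-X$ has treewidth at most $c_2$, we have $\|G'\|\le C_1(|X|+\eg(G)+1)$.
\end{lemma}

\begin{proof}
Enumerate the narrow reductions.
We claim that there is $C_1$ such that one of the first $C_1$ of them is $1/C_1$-successful on $G$ whenever $G-X$ has treewidth at most $c_2$ and $\|G\|>C_1(|X|+\eg(G)+1)$.

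Otherwise, counterexamples for $C_1=1,2,\dots$ form a low-genus sequence with $|X|=o(n)$.
For each $R$, the marked set of a random $R$-view avoids $X$ with probability tending to $1$.
So all finite subgraphs of $L$ have treewidth at most $c_2$.
By Halin's theorems~\cite{Hal}, an end with unboundedly many disjoint rays contains a subdivided hexagonal grid.
As $L$ has at most two ends, it is narrow.
This contradicts Proposition~\ref{prop:narrow}.

Apply the first successful one of these $C_1$ reductions for as long as there is one that shrinks the graph by the factor $1-1/C_1$.
The sizes decrease geometrically.
Taking minors increases neither the genus nor the least possible size of $X$.
So the final graph satisfies the bound, provided that we take $C_1\ge C_0$.
\end{proof}

The \emph{$R$-th wide reduction} applies $\Map_R$ if all vertices are $R$-forced.
Otherwise it applies $\Flatten_R$, followed by the reduction of Lemma~\ref{lem:shrink}.

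\begin{proposition}\label{prop:progress}
There are $C_2$, $\eta>0$ and a finite list of reductions such that one of them is $\eta$-successful on every $3$-connected graph $G$ with $\|G\|>C_2(\eg(G)+1)$.
\end{proposition}

\begin{proof}
Enumerate all narrow and wide reductions.
Suppose that the statement fails.
Then for every $k$ there is $G_k$ with $\|G_k\|>k(\eg(G_k)+1)$ on which none of the first $k$ reductions is $1/k$-successful.
This is a low-genus sequence.
By Proposition~\ref{prop:narrow}, its limit is almost surely not narrow.

Take $R$ from Lemma~\ref{lem:modulator}, with $\eps=1/(4C_1)$.
For large $k$, the $R$-th wide reduction either finishes $G_k$, or outputs a $3$-connected graph of Euler genus at most $g$ and size at most
$$C_1(\eps n+g+1)\le\|G_k\|/2.$$
This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:kernel}]
In each round, run all reductions in the list of Proposition~\ref{prop:progress}.
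If one of them ends with \Map{} or \Ring, return the output of the first such reduction.
Otherwise, all outputs are $3$-connected and have Euler genus at most $\eg(G)$.
Continue with the first one whose size has dropped by the factor $1-\eta$.
If there is none, return the first smallest graph among the outputs and the current graph.
By Proposition~\ref{prop:progress}, the returned graph has size at most $\max(C_0,C_2)(\eg(G)+1)$.

All choices are invariant, and none of them uses the value of $\eg(G)$.
The sizes decrease geometrically, so the composition of the rounds is a reduction.
\end{proof}

\section{Complexity of the algorithm and summary}\label{sec:summary}

We now prove Theorem~\ref{thm:main}.

\heading{Graphs that are not $3$-connected.}
We follow the classical method for planar graphs.
Decompose $G$ into components, blocks and triconnected components in linear time~\cite{HT}.
The resulting trees are invariant, and we root them at their centers.
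Each triconnected component, or \emph{skeleton}, is a cycle, a bundle of parallel edges, or a $3$-connected graph.
The skeletons have total size $\calO(\|G\|)$.

Process the blocks by decreasing depth.
In a block, the parent cut vertex gets a special color, and every other vertex is colored by the sorted list of the ranks of its child blocks.
The color of a vertex is used only in the topmost skeleton containing it.
For all blocks of the same depth together, process the skeletons by decreasing depth.
Color each dart of a child virtual edge by the rank of the subgraph attached there, taken in that direction.
For each of the two directions of the parent virtual edge, mark this dart and label the skeleton canonically.
Cycles and bundles are handled by~\cite{Boo} and by sorting.
For a $3$-connected skeleton, we use Theorem~\ref{thm:kernel} and then the general algorithm.

The resulting strings of one depth are ranked together.
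A constant number of radix sorts per depth also renumbers the colors within each skeleton.
As for trees~\cite{AHU}, all sorting takes linear time.
A traversal from the roots then gives the canonical labeling of $G$.
The group $\Aut(G)$ is generated by the lifts of the automorphisms of the marked skeletons, and by the exchanges of isomorphic siblings.
Each lift is written out by one traversal.

\heading{Total size of the kernels.}
A $3$-connected skeleton of Euler genus $g_i$ costs $\calO(\tau(\calO(g_i+1)))$ beyond the linear term.
For $g_i\le2$ this is constant.
There may be linearly many such skeletons, and they contribute $\calO(\|G\|)$.

Consider a block with $k\ge1$ skeletons of Euler genus at least $3$.
Cut its tree into $k$ subtrees, each containing one of them.
The block is then obtained by $k-1$ two-sums from graphs that contain these skeletons as minors.
The Euler genus is additive when two graphs are glued along an edge~\cite{Mil87}, and deleting the edge lowers it by at most $2$.
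So the block has Euler genus at least
$$\sum g_i-2(k-1)\ \ge\ \sum(g_i-2)\ \ge\ \tfrac14\sum(g_i+1).$$
The Euler genus is also additive over blocks~\cite{MT}.
Hence $\sum(g_i+1)\le4g$ over all skeletons with $g_i\ge3$.
Since $\tau$ is superadditive, these skeletons cost $\calO(\tau(Cg))$ together.
This proves Theorem~\ref{thm:main}.\qed

\heading{Summary of the algorithm.}
We split the input into triconnected components.
Each $3$-connected one is shrunk in rounds, by a fixed finite list of narrow and wide reductions, until its size is linear in its genus.
The general algorithm is called only on these kernels.
Its answers are lifted back through the rounds and through the decomposition trees.

\end{document}
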